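\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Algebraic varieties with homologically finite covers]{Algebraic
varieties with\\ homologically finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Koll\'ar and Pardon \cite{KP} proposed to describe the smooth projective
varieties whose universal cover is simple, be it from the algebraic, the
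complex analytic or the topological point of view. Building on their work
and on \cite{CHK}, the algebraic problem has now been solved.

\begin{thm} \cite[Thm.1.1]{OAI} \label{semialg.thm}
The universal cover of a normal projective variety is biholomorphic to a
semialgebraic open subset of a projective variety iff it is a product
${\mathbb D}\times\C^r\times F$, with ${\mathbb D}$ a bounded symmetric
domain and $F$ normal, projective and simply connected.
\end{thm}

Such a cover is fibered by compact subvarieties. The fibers carry all of
its topology and the base is contractible. One may hope that this much is
forced by topology alone.

\begin{ques}\label{main.ques}
Let $X$ be a smooth projective variety whose universal cover has the
homotopy type of a finite CW complex. Is there an equidimensional morphism
$X\to Y$ that lifts to a proper map from the universal cover onto a
$\Q$-acyclic space?
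\end{ques}

The difficulty is to find any morphism at all. In the earlier results
\cite{KP, LMW} it is either part of the data or comes from a target that is
known in advance: the Albanese variety if the group is abelian, or a
locally symmetric variety if it is a lattice. The second case rests on the
rigidity of harmonic maps \cite{Siu}. Proving that a harmonic map is
holomorphic takes strong conditions on the curvature tensor of the target;
negative sectional curvature is not enough for that method.

We construct the morphism with no target given, for a class of groups that
contains all hyperbolic, CAT(0) and automatic groups. This is a partial
answer to Question \ref{main.ques}. Besides the condition on the group, we
need a boundedness condition on the cohomology of the cover and
$\chi(X,\OO_X)\neq 0$. As in \cite[Thm.3]{KP}, the cover need not be the
universal one. Combable groups and bounded classes are defined in
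(\ref{comb.defn}) and (\ref{coeff.defn}).

\begin{thm}\label{main.thm}
Let $X$ be a smooth projective variety of dimension $n$ and
$\tilde X\to X$ a connected Galois cover whose group $\Gamma$ is combable.
Assume that
\begin{enumerate}
\item $H^*(\tilde X,\C)$ is finite dimensional and consists of bounded
classes, and
\item $\chi(X,\OO_X)\neq 0$.
\end{enumerate}
Then the top degree in which $H^*(\tilde X,\C)$ is nonzero is an even
number $2k$. There is a normal complex space $\tilde Y$ with a properly
discontinuous $\Gamma$-action and a proper, equivariant, holomorphic
surjection $\tilde g:\tilde X\to\tilde Y$ such that
\begin{enumerate}\setcounter{enumi}{2}
\item $Y:=\tilde Y/\Gamma$ is a projective variety of dimension $n-k$,
\item every fiber $\tilde X_y$ of $\tilde g$ is connected of pure dimension
$k$, and the restriction $H^*(\tilde X,\Q)\to H^*(\tilde X_y,\Q)$ is
injective, and
\item $\tilde Y$ is $\Q$-acyclic.
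\end{enumerate}
\end{thm}

\begin{rem}\label{hyp.rem}
Assumption (\ref{main.thm}.1) holds in each of the following cases.
\begin{enumerate}
\item $\Gamma$ is hyperbolic, $H^*(\tilde X,\C)$ is finite dimensional and
$\Gamma$ acts on it through a finite group; see (\ref{hyp.lem}).
\item $H^*(X,\C)\to H^*(\tilde X,\C)$ is onto. By \cite[Sec.II.1]{Bla}, this
happens if $\tilde X$ is homotopy equivalent to a simply connected, smooth
projective variety and $\Gamma$ acts trivially on its cohomology.
\end{enumerate}
Assumption (\ref{main.thm}.2) serves only to produce one nonzero $L^2$
holomorphic form on $\tilde X$, of any degree. It cannot simply be dropped,
and $\tilde g$ need not be smooth; see (\ref{exmps}).
\end{rem}

Here is a special case. It can be read as a rigidity theorem for targets
that are only assumed to have nonpositive sectional curvature.

\begin{cor}\label{npc.cor}
Let $B$ be a closed Riemannian manifold of nonpositive sectional curvature
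and $F$ a simply connected finite CW complex. Let $X$ be a smooth
projective variety with $\chi(X,\OO_X)\neq0$ that is homotopy equivalent to
$B\times F$. Then the projection $X\to B$ is homotopic to a composite
$$
X\stackrel{g}{\longrightarrow}Y\stackrel{h}{\longrightarrow}B,
$$
where $g$ is an equidimensional morphism onto a normal projective variety
and $h$ induces isomorphisms on $\pi_1$ and on $\pi_i\otimes\Q$ for all
$i\geq2$.
\end{cor}

The analytic part of the proof is the next theorem, where the group is
arbitrary. A form on $\tilde X$ has {\it linear growth} if its norm is at
most $C\bigl(1+\operatorname{dist}(x_0,\cdot)\bigr)$ for a metric pulled
back from $X$.

\begin{thm}\label{fibr.thm}
Let $X$ be a smooth projective variety of dimension $n$ with a K\"ahler
form $\omega$, let $\tilde X\to X$ be a connected Galois cover with infinite
group $\Gamma$ and let $0\leq k<n$. Assume that on $\tilde X$
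\begin{enumerate}
\item $\omega^{k+1}$ has a primitive of linear growth, and
\item there is a nonzero $L^2$ holomorphic $(n-k)$-form.
\end{enumerate}
Then there is a proper, $\Gamma$-equivariant, holomorphic surjection
$\tilde g:\tilde X\to\tilde Y$ onto a normal space, all of whose fibers are
connected of pure dimension $k$. The action on $\tilde Y$ is properly
discontinuous and $\tilde Y/\Gamma$ is projective.
\end{thm}

The argument of Gromov \cite{Gro91}, Jost--Zuo \cite{JZ} and Cao--Xavier
\cite{CX} shows that (\ref{fibr.thm}.1) rules out $L^2$ harmonic forms of
degree $<n-k$. Thus Theorem \ref{fibr.thm} concerns the first degree that
is left open. The case $k=n-1$ is Gromov's theorem on $L^2$ holomorphic
1-forms \cite{Gro89}.

\begin{say}[Main steps of the proof]
Section \ref{top.sect} reduces Theorem \ref{main.thm} to Theorem
\ref{fibr.thm}. A Leray--Hirsch theorem with $\ell^\infty$ coefficients
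gives the primitive of $\omega^{k+1}$. The same theorem with $\ell^2$
coefficients turns an $L^2$ holomorphic form of unknown degree into one of
degree $n-k$.

The main point, treated in Section \ref{an.sect}, is that all $L^2$
holomorphic $(n-k)$-forms are decomposable and pointwise proportional, as
if they were top forms on a base. For 1-forms this is expressed by
$\eta_1\wedge\eta_2=0$, but in higher degrees wedge products say too
little. Instead we use the infinite volume of $\tilde X$ to find K\"ahler
forms $\alpha=\omega+dd^c\phi$ that put a very large volume $\Lambda$ into a
fixed small ball. Their eigenvalues are constrained in two ways.
\begin{enumerate}
\item[(i)] By Stokes' theorem, the $L^2$ norms of holomorphic forms do not
grow with $\Lambda$. If the forms are not as claimed, this keeps $k+1$
eigenvalues of $\alpha$ bounded.
\item[(ii)] The other $n-k-1$ eigenvalues must then account for all of the
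volume. So $\Lambda^{-1}\alpha^{n-k-1}$ has a limit which is a nonzero closed
positive current of finite mass.
\end{enumerate}
Such a current is incompatible with (\ref{fibr.thm}.1). Once the forms are
proportional, their ratios have compact level sets, and these are the
general fibers of $\tilde g$.
\end{say}

\section{Covers with finite dimensional cohomology}\label{top.sect}

\begin{say}[Notation]\label{notation}
From now on $(X,\omega)$ is a smooth projective variety of dimension $n$
with a K\"ahler form and $\tilde X\to X$ is a connected Galois cover with
infinite group $\Gamma$. Norms are taken with respect to $\omega$ and
$\vol(E):=\int_E\omega^n$. We fix a word metric $d$ on $\Gamma$ and write
$|g|:=d(1,g)$. The letters $c,C$ denote positive constants.

Let $\{\chi_g\}_{g\in\Gamma}$ be a smooth partition of unity on $\tilde X$
formed by the translates of one compactly supported function. Then
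$\rho:=\sum_g|g|\chi_g$ has bounded first and second derivatives and
$1+\rho$ is comparable to $1+\operatorname{dist}(x_0,\cdot)$. Fix a smooth
$\kappa:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on
$[2,\infty)$. For $R\geq1$ the function $\kappa_R:=\kappa(\rho/R)$ has
compact support and
$$
|d\kappa_R|+|dd^c\kappa_R|\leq C/R.
\eqno{(\ref{notation}.1)}
$$
\end{say}

The following is the cutoff argument of \cite{JZ, CX}.

\begin{lem}\label{cutoff.lem}
Assume that $\omega^{k+1}$ has a primitive of linear growth on $\tilde X$.
\begin{enumerate}
\item If $Z$ is a closed current of dimension $2k+2$ and of finite mass on
$\tilde X$ then $\langle Z,\omega^{k+1}\rangle=0$.
\item There are no nonzero $L^2$ harmonic $i$-forms on $\tilde X$ for
$|i-n|>k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta$ be the primitive. Then
$\langle Z,\kappa_R\,\omega^{k+1}\rangle=-\langle Z,d\kappa_R\wedge\theta\rangle$.
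The forms $d\kappa_R\wedge\theta$ are bounded independently of $R$ and
supported in $\{\rho\geq R\}$. Letting $R\to\infty$ gives (1).

Let $h$ be an $L^2$ harmonic form of degree $i<n-k$. Then
$h':=\omega^{k+1}\wedge h$ is also harmonic. As $\tilde X$ is complete, $h$
and $*\bar h'$ are closed. Applying (1) to the integrable form
$h\wedge*\bar h'$ we get $h'=0$. Multiplication by $\omega^{k+1}$ is
injective on $i$-forms, so $h=0$. The Hodge star takes care of $i>n+k$.
\end{proof}

\begin{defn}[Coefficients]\label{coeff.defn}
The spaces $\C\Gamma\subset\ell^2\subset\ell^\infty$ of finitely supported,
square summable and bounded functions on $\Gamma$ are $\Gamma$-modules under
left translation, hence local systems on $X$. Triangulate $X$. The cochains
of $X$ with these coefficients are the finitely supported, square summable
and bounded simplicial cochains of $\tilde X$. A class in
$H^*(\tilde X,\C)$ is called {\it bounded} if it is represented by a bounded
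simplicial cocycle. Classes pulled back from $X$ are bounded.

By the Poincar\'e lemma for Banach space valued forms,
$H^*(X,\ell^\infty)$ (resp.\ $H^*(X,\ell^2)$) is also computed by the forms
on $\tilde X$ all of whose derivatives are bounded (resp.\ in $L^2$). The
cup product defined by pointwise multiplication
$\ell^2\otimes\ell^\infty\to\ell^2$ corresponds to the wedge product.

We write $\bar H^*$ for reduced cohomology, that is, cocycles modulo the
closure of the coboundaries. By \cite{Dod}, $\bar H^i(X,\ell^2)$ is the
space of $L^2$ harmonic $i$-forms on $\tilde X$.
\end{defn}

\begin{defn}[Combable groups]\label{comb.defn}
We call $\Gamma$ {\it combable} if there are a constant $C$ and maps
$s_t:\Gamma\to\Gamma$ for $t=0,1,2,\dots$ such that $s_0(g)=1$,
$s_t(g)=g$ for $t\geq C|g|$, and
$$
d\bigl(s_t(g),s_{t+1}(g)\bigr)\leq C,\qquad
d\bigl(s_t(g),s_t(h)\bigr)\leq C\,d(g,h).
$$
Examples are automatic groups, in particular hyperbolic groups \cite{Eps},
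and groups that act properly and cocompactly by isometries on a CAT(0)
space \cite{AB}. A combable group is of type $FP_\infty$ \cite{Alo}.
\end{defn}

Coning off along the combing (cf.\ \cite[Chap.10]{Eps}) gives the
following.

\begin{lem}\label{comb.lem}
Let $\Gamma$ be combable and $i>0$. Then every class in the image of
$H^i(\Gamma,\ell^\infty)\to H^i(X,\ell^\infty)$ is represented by a form
that has a primitive of linear growth on $\tilde X$.
\end{lem}

\begin{proof}
A class in $H^i(\Gamma,\ell^\infty)$ is given by an alternating function
$u:\Gamma^{i+1}\to\C$ with $\delta u=0$ that is bounded on each
$\Gamma$-orbit. Thus $u$ is bounded on the tuples of any given diameter. Its
pull-back to $X$ is represented by
$$
W(u):=\sum u(g_0,\dots,g_i)\,\chi_{g_0}\,d\chi_{g_1}\wedge\dots\wedge
d\chi_{g_i}.
$$
This formula makes sense for arbitrary cochains, it satisfies $dW=W\delta$
and only tuples of bounded diameter contribute to it. Set
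$$
v_t(g_0,\dots,g_{i-1}):=\sum_{l=0}^{i-1}(-1)^l\,
u\bigl(s_tg_0,\dots,s_tg_l,s_{t+1}g_l,\dots,s_{t+1}g_{i-1}\bigr).
$$
The prism formula gives $\delta v_t=s_{t+1}^*u-s_t^*u$. Since $u$ is
alternating, $s_0^*u=0$ and $v_t(g_0,\dots,g_{i-1})=0$ for
$t\geq C\max_l|g_l|$. Thus $v:=\sum_tv_t$ is defined and $\delta v=u$. On
tuples of bounded diameter the $v_t$ are bounded independently of $t$, hence
$|v|\leq C(1+|g_0|)$ there. So $W(v)$ has linear growth.
\end{proof}

\begin{say}[The spectral sequence of the cover]\label{ss.say}
Assume that $H^q:=H^q(\tilde X,\C)$ is finite dimensional for every $q$, and
let $M$ be one of $\C\Gamma,\ell^2,\ell^\infty$. The spectral sequence of
the homotopy fibration $\tilde X\to X\to B\Gamma$ reads
$$
E_2^{i,q}(M)=H^i(\Gamma,H^q\otimes M)\ \Rightarrow\ H^{i+q}(X,M).
$$
It is a module over the spectral sequence with coefficients $\ell^\infty$.

Suppose that the image of $\Gamma$ in $GL(H^q)$ is bounded. We view elements
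of $H^q\otimes M$ as functions $\Gamma\to H^q$. For $x\in H^q$ the function
$\hat x(g):=g\cdot x$ is an invariant element of $H^q\otimes\ell^\infty$. If
$x_1,\dots,x_r$ is a basis of $H^q$ then
$$
M^r\to H^q\otimes M,\qquad (m_j)\mapsto\textstyle\sum_j m_j\hat x_j
\eqno{(\ref{ss.say}.1)}
$$
is an isomorphism of $\Gamma$-modules, since the matrices of $g$ and
$g^{-1}$ are bounded.

If $b$ is a bounded cocycle with class $x$, then $g\cdot x$ has bounded
values on each fixed cycle, and $[b]\in H^q(X,\ell^\infty)$ restricts to
$\hat x\in E_2^{0,q}(\ell^\infty)$. In particular, (\ref{main.thm}.1)
implies that the image of $\Gamma$ in $GL(H^q)$ is bounded.
\end{say}

\begin{lem}\label{hyp.lem}
Let $\Gamma$ be hyperbolic. If $H^*(\tilde X,\C)$ is finite dimensional and
the image of $\Gamma$ in its linear group is bounded, then every class in
$H^*(\tilde X,\C)$ is bounded.
\end{lem}

\begin{proof}
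By \cite{Min}, $H^i(\Gamma,\ell^\infty)=0$ for $i\geq2$. By
(\ref{ss.say}.1) the same holds for $E_2^{i,q}(\ell^\infty)$. Hence every
$\hat x$ lifts to $H^q(X,\ell^\infty)$, and a lift is a bounded cocycle
representing $x$.
\end{proof}

\begin{lem}\label{LH.lem}
Assume that $\Gamma$ is combable and that (\ref{main.thm}.1) holds. Let
$b_j$ be bounded cocycles, of degrees $q_j$, whose classes form a basis of
$H^*(\tilde X,\C)$. Then
$$
\textstyle\bigoplus_jH^{*-q_j}(\Gamma,M)\to H^*(X,M),\qquad
(a_j)\mapsto\sum_j a_j\cup b_j
$$
is an isomorphism for $M=\C\Gamma,\ell^2,\ell^\infty$. For $M=\ell^2$ the
same is true in reduced cohomology.
\end{lem}

\begin{proof}
In (\ref{ss.say}), the classes from $H^*(\Gamma,M)$ and the restrictions of
the $b_j$ are permanent cycles. By (\ref{ss.say}.1) their products identify
$\bigoplus_jH^*(\Gamma,M)$ with $E_2(M)$. So the spectral sequence
degenerates and the first claim follows.

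Compute $H^*(\Gamma,\ell^2)$ from a resolution of $\C$ by finitely generated
free $\C\Gamma$-modules. Our map is then induced by a bounded map of
complexes of Hilbert spaces. Its cone is an exact complex of Hilbert spaces,
hence has a bounded contracting homotopy. Thus the map is a bounded homotopy
equivalence, and these induce isomorphisms on reduced cohomology.
\end{proof}

\begin{prop}\label{top.prop}
Assume that $\Gamma$ is combable, that (\ref{main.thm}.1) holds and that
$\tilde X$ carries a nonzero $L^2$ holomorphic form. Let $m$ be the largest
integer with $H^m(\tilde X,\C)\neq0$. Then $m=2k$ for some $k<n$, and
(\ref{fibr.thm}.1--2) hold for this $k$.
\end{prop}

\begin{proof}
Set $k:=\lfloor m/2\rfloor$. As $\tilde X$ is not compact, $k<n$. By
(\ref{LH.lem}) we can write $[\omega^{k+1}]=\sum_ju_j\cup b_j$ in
$H^*(X,\ell^\infty)$, where $u_j\in H^*(\Gamma,\ell^\infty)$ has degree
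$2k+2-q_j>0$. Represent the $b_j$ by bounded closed forms, denoted by the
same letters. By (\ref{comb.lem}) there are forms $\theta_j$ of linear growth
and a bounded form $\theta'$ such that
$$
\omega^{k+1}=d\bigl(\textstyle\sum_j\theta_j\wedge b_j+\theta'\bigr).
$$
This is (\ref{fibr.thm}.1).

Suppose that $\bar H^i(\Gamma,\ell^2)\neq0$. Since both $0$ and $m$ occur
among the $q_j$, (\ref{LH.lem}) shows that $\bar H^*(X,\ell^2)$ is nonzero
in degrees $i$ and $i+m$. By (\ref{cutoff.lem}.2),
$n-k\leq i\leq i+m\leq n+k$. Hence
$$
\bar H^i(\Gamma,\ell^2)\neq0\quad\Longrightarrow\quad
m=2k\ \mbox{ and }\ i=n-k.
\eqno{(\ref{top.prop}.1)}
$$

Let $\eta$ be a nonzero $L^2$ holomorphic $r$-form. It is harmonic, so its
reduced class is $\sum_j[a_j\wedge b_j]$, where the $a_j$ are $L^2$ harmonic
forms whose classes come from $\bar H^*(\Gamma,\ell^2)$. They are not all
zero. By (\ref{top.prop}.1), $m=2k$ and every nonzero $a_j$ has degree
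$n-k$. Pairing with the closed $L^2$ form $\bar\eta\wedge\omega^{n-r}$ gives
$$
0\neq\int_{\tilde X}\eta\wedge\bar\eta\wedge\omega^{n-r}
=\sum_j\int_{\tilde X}a_j\wedge b_j\wedge\bar\eta\wedge\omega^{n-r}.
$$
Since $\bar\eta\wedge\omega^{n-r}$ has type $(n-r,n)$, only the
$(n-k,0)$-parts of the $a_j$ contribute on the right. So one of these parts
is nonzero. It is $L^2$ and harmonic, hence holomorphic. This is
(\ref{fibr.thm}.2).
\end{proof}

\section{Square integrable holomorphic forms}\label{an.sect}

We keep the notation of (\ref{notation}). The goal of this section is
Theorem \ref{fibr.thm}, from which Theorem \ref{main.thm} follows quickly.

\begin{say}[The Dirichlet problem]\label{GL.say}
We use the following case of \cite[Thm.1.1]{GL}. Let $\bar\Omega$ be a
compact K\"ahler manifold with smooth boundary and $\psi(x,t)$ a smooth
positive function on $\bar\Omega\times\R$, increasing in $t$. Suppose that
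some $\underline\phi\in C^\infty(\bar\Omega)$ vanishes on $\partial\Omega$
and satisfies
$$
\omega+dd^c\underline\phi>0,\qquad
(\omega+dd^c\underline\phi)^n\geq\psi(x,\underline\phi)\,\omega^n.
$$
Then there is a $\phi\in C^\infty(\bar\Omega)$, vanishing on
$\partial\Omega$, such that $\omega+dd^c\phi>0$ and
$(\omega+dd^c\phi)^n=\psi(x,\phi)\,\omega^n$.
\end{say}

Concentrating volume by a Monge--Amp\`ere equation is a method of Demailly
\cite{Dem}; see also \cite{DP}. On an infinite cover the supply of volume is
unlimited. What matters is that moving an amount $\Lambda$ changes all the
mixed volumes by only $O(\Lambda)$.

\begin{lem}\label{inflate.lem}
Let $U\subset\tilde X$ be a nonempty, relatively compact, open set. There is
a constant $C_0$ with the following property. For every $\Lambda\geq1$ and
every compact $K\subset\tilde X$ there are a relatively compact domain
$\Omega\supset K\cup\bar U$ with smooth boundary and a function
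$\phi\in C^\infty(\bar\Omega)$ such that $\alpha:=\omega+dd^c\phi>0$ and
\begin{enumerate}
\item $\alpha^n\geq e^{-1}\Lambda\,\omega^n$ on a subset of $U$ of volume
$\geq\frac12\vol(U)$,
\item $\int_E\alpha^q\wedge\omega^{n-q}\leq\vol(E)+C_0\Lambda$ for every
Borel set $E\subset\Omega$ and $0\leq q\leq n$,
\item $\phi\leq0$, $\phi|_{\partial\Omega}=0$ and
$\int_{\partial\Omega}d^c\phi\wedge\omega^{n-1}\leq C_0\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a smooth, compactly supported $f:\tilde X\to[0,1]$ that equals $1$ on
$U$ and set $C_0:=\int f\omega^n$. We solve
$$
\alpha^n=\bigl(e^{N\phi}+\Lambda f e^{\beta\phi}\bigr)\,\omega^n
\ \mbox{ on }\Omega,\qquad \phi|_{\partial\Omega}=0,
\eqno{(\ref{inflate.lem}.4)}
$$
choosing first $\beta>0$, then $\Omega$ and finally $N\geq1$.

Since $\tilde X$ has infinite volume, there are connected open sets
$U\subset U'\Subset U''\Subset\tilde X$ with
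$(1-e^{-1})\vol(U')>C_0\Lambda$. The $\omega$-plurisubharmonic functions
$u\leq0$ on $U''$ with $\sup_{U'}u\geq-1$ form a bounded set in
$L^1_{\rm loc}(U'')$. Let $A$ be a bound for $\int_U|u|\,\omega^n$ on this
set and put $\beta:=\vol(U)/(2A)$.

Choose $M>0$ with $\Lambda e^{-\beta M}\leq2^{-n-1}$. By
(\ref{notation}.1) there is an $R$ such that $\kappa_R=1$ on $\supp f$ and
$M\,dd^c\kappa_R\leq\omega/4$. Let $\Omega$ be a relatively compact domain
with smooth boundary that contains $K$, $\bar U''$ and $\supp\kappa_R$. Let
$v$ solve the linear problem $dd^cv\wedge\omega^{n-1}=\omega^n$ on $\Omega$
with $v|_{\partial\Omega}=0$. Then $v<0$ in $\Omega$, and for small
$\epsilon>0$ we have
$$
\epsilon\,dd^cv\geq-\omega/4\quad\mbox{and}\quad
(\omega+\epsilon\,dd^cv)^n\geq\omega^n\quad\mbox{on }\bar\Omega.
$$
Choose $N\geq1$ such that $e^{N\epsilon v}\leq2^{-n-1}$ on $\supp\kappa_R$.

Then $\underline\phi:=\epsilon v-M\kappa_R$ is a subsolution of
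(\ref{inflate.lem}.4). Indeed, on $\supp\kappa_R$ the left hand side is
$\geq2^{-n}\omega^n$ and the right hand side is $\leq2^{-n}\omega^n$.
Elsewhere they are $\geq\omega^n$ and $\leq\omega^n$. So (\ref{GL.say})
gives a solution $\phi$. At an interior maximum of $\phi$ we have
$\alpha^n\leq\omega^n$, hence $\phi\leq0$.

By Stokes' theorem,
$$
F_q:=\int_\Omega(\alpha^q-\omega^q)\wedge\omega^{n-q}
=\sum_{i=0}^{q-1}\int_{\partial\Omega}
d^c\phi\wedge\alpha^i\wedge\omega^{n-1-i}.
$$
Along $\partial\Omega$, $d\phi$ is a nonnegative multiple of the outward
conormal, so each boundary integrand is nonnegative. Thus
$0=F_0\leq F_1\leq\dots\leq F_n$. Computing $F_n$ from
(\ref{inflate.lem}.4) we obtain
$$
F_q+\int_\Omega\bigl(1-e^{N\phi}\bigr)\,\omega^n\leq C_0\Lambda
\qquad\mbox{for }0\leq q\leq n.
\eqno{(\ref{inflate.lem}.5)}
$$
The case $q=1$ gives (3). By the inequality of arithmetic and geometric
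means,
$\alpha^q\wedge\omega^{n-q}\geq(\alpha^n/\omega^n)^{q/n}\omega^n
\geq e^{N\phi}\omega^n$. Therefore
$$
\int_E\alpha^q\wedge\omega^{n-q}
\leq\vol(\Omega)+F_q-\int_{\Omega\setminus E}e^{N\phi}\omega^n
\leq\vol(E)+C_0\Lambda,
$$
which is (2).

Finally, (\ref{inflate.lem}.5) and the choice of $U'$ show that
$\sup_{U'}\phi\geq-1$. Hence $\int_U|\beta\phi|\,\omega^n\leq\frac12\vol(U)$,
and so $\beta\phi\geq-1$ on at least half of $U$. This gives (1).
\end{proof}

A positive $(n-1,n-1)$-form $T$ defines a semipositive Hermitian form
$\xi\mapsto(\sqrt{-1}\,\xi\wedge\bar\xi\wedge T)/\omega^n$ on the
$(1,0)$-covectors at each point. We call its rank the {\it rank} of $T$. The
next result is the key step. Testing a solution of a Monge--Amp\`ere
equation against such a form is an idea that we take from the work of Chiose
\cite{Chi} and Popovici \cite{Pop} on compact manifolds.

\begin{prop}\label{rank.prop}
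Assume that $\omega^{k+1}$ has a primitive of linear growth on $\tilde X$.
Let $T$ be a smooth, closed, positive $(n-1,n-1)$-form on $\tilde X$ that is
integrable and tends to $0$ at infinity. Then $T$ has rank $\leq k$ at every
point.
\end{prop}

\begin{proof}
Otherwise there is a small ball $U$ such that $T$ has rank $\geq k+1$ on
$\bar U$. For $\Lambda\geq1$ choose a compact set
$K\supset\{\rho\leq\Lambda\}$ outside of which $|T|\leq1/\Lambda$, and let
$\Omega,\phi,\alpha$ be given by (\ref{inflate.lem}). The constants below do
not depend on $\Lambda$.

On $\partial\Omega$ we have $T\leq C\Lambda^{-1}\omega^{n-1}$. So
(\ref{inflate.lem}.3) implies that
$$
\int_\Omega\alpha\wedge T=\int_\Omega\omega\wedge T+
\int_{\partial\Omega}d^c\phi\wedge T\leq C.
\eqno{(\ref{rank.prop}.1)}
$$
Let $0<\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of $\alpha$ with
respect to $\omega$. The trace of $\alpha$ on any subspace of dimension
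$k+1$ is at least $\lambda_{k+1}$. On $U$ the form $T$ has $k+1$ eigenvalues
that are bounded below, hence
$\alpha\wedge T\geq c\,\lambda_{k+1}\,\omega^n$ there. By
(\ref{rank.prop}.1) there is a constant $C_1$ such that
$\lambda_{k+1}\leq C_1$ on a subset of $U$ of volume $\geq\frac34\vol(U)$.
Combining this with (\ref{inflate.lem}.1), we see that
$$
\lambda_{k+2}\cdots\lambda_n\geq e^{-1}C_1^{-k-1}\Lambda
$$
on a subset of $U$ of volume $\geq\frac14\vol(U)$. Thus the closed positive
forms $Z_\Lambda:=\Lambda^{-1}\alpha^{n-k-1}$ satisfy
$$
\int_UZ_\Lambda\wedge\omega^{k+1}\geq c
\quad\mbox{and}\quad
\int_EZ_\Lambda\wedge\omega^{k+1}\leq C_0+\Lambda^{-1}\vol(E),
$$
where the second inequality is (\ref{inflate.lem}.2).

As $\Lambda\to\infty$, the domains $\Omega$ exhaust $\tilde X$, and a
subsequence of the $Z_\Lambda$ converges weakly to a closed positive current
$Z$ of bidimension $(k+1,k+1)$ on $\tilde X$. The measure
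$Z\wedge\omega^{k+1}$ has total mass $\leq C_0$ and gives mass $\geq c$ to
$\bar U$. This contradicts (\ref{cutoff.lem}.1).
\end{proof}

\begin{cor}\label{rank1.cor}
Assume that $\omega^{k+1}$ has a primitive of linear growth on $\tilde X$,
where $0<k<n$, and set $p:=n-k$. Then any two $L^2$ holomorphic $p$-forms
$\eta_1,\eta_2$ on $\tilde X$ are decomposable and linearly dependent at
every point.
\end{cor}

\begin{proof}
On a complete K\"ahler manifold, $L^2$ holomorphic forms are closed. Ours
also tend to $0$ at infinity by the mean value inequality. So
(\ref{rank.prop}) applies to
$$
T:=(\sqrt{-1})^{p^2}\bigl(\eta_1\wedge\bar\eta_1+\eta_2\wedge\bar\eta_2\bigr)
\wedge\omega^{k-1}.
$$
The associated Hermitian form is a positive multiple of
$|\xi\wedge\eta_1|^2+|\xi\wedge\eta_2|^2$. At every point its kernel
contains $p$ independent covectors $\xi_1,\dots,\xi_p$. Hence both
$\eta_1$ and $\eta_2$ are multiples of $\xi_1\wedge\dots\wedge\xi_p$.
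\end{proof}

Gromov showed how $L^2$ sections cut out compact subvarieties; see
\cite[Sec.3.2]{Gro91} and \cite[Chap.15]{Kol95}. The following is the version
of his argument that we need.

\begin{lem}\label{compact.lem}
Notation and assumptions as in (\ref{fibr.thm}), with $k>0$. Then a general
point of $\tilde X$ lies on a compact subvariety of dimension $k$, and there
are no compact subvarieties of larger dimension.
\end{lem}

\begin{proof}
The second claim holds since $\omega^j$ is exact on $\tilde X$ for $j>k$.

Let $V\neq0$ be the Hilbert space of $L^2$ holomorphic $p$-forms, where
$p=n-k$. It generates a coherent, $\Gamma$-invariant subsheaf of
$\Omega^p_{\tilde X}$, which has rank 1 by (\ref{rank1.cor}). This descends
to a subsheaf of $\Omega^p_X$. Choose a smooth modification $X'\to X$ on
which its pull-back modulo torsion is a line bundle $L$, and fix a metric on
$L$. On $\tilde X':=X'\times_X\tilde X$, the elements of $V$ are sections of
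$L$ without common zeros. Write $|\eta|_L$ for their pointwise norm. By the
closed graph theorem $V\to H^0(\tilde X',L)$ is continuous. As $\Gamma$ acts
cocompactly on $\tilde X'$ and unitarily on $V$, it follows that
$$
|\eta|_L\leq C\|\eta\|\quad\mbox{on }\tilde X',\mbox{ for every }\eta\in V.
\eqno{(\ref{compact.lem}.1)}
$$

Let $x\in\tilde X$ be a point over which $\tilde X'\to\tilde X$ is an
isomorphism and at which not all of $V$ vanishes. Then
$V_x:=\{\eta\in V:\eta(x)=0\}$ is a closed hyperplane. Let $\eta_0$ be a unit
vector orthogonal to it and let $S\subset\tilde X'$ be the common zero set
of the elements of $V_x$, viewed as sections of $L$.

Near $x$ the form $\eta_0$ is closed, decomposable and nowhere zero, so its
kernel is a foliation with leaves of dimension $k$. Every $\eta\in V$ is
locally $h\eta_0$ with $dh\wedge\eta_0=0$, so $h$ is constant on the leaves.
Therefore $\dim_xS\geq k$.

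It remains to show that $S$ is compact. If not, there are
$g_i\to\infty$ in $\Gamma$ and $z_i\to z$ in $\tilde X'$ such that
$g_iz_i\in S$. Pick $\eta\in V$ with $|\eta|_L(z)>0$ and set
$c_i:=\langle g_i\eta,\eta_0\rangle$. Then $c_i\to0$, since both forms are
in $L^2$. As $g_i\eta-c_i\eta_0\in V_x$ vanishes at $g_iz_i$, we get from
(\ref{compact.lem}.1) that
$$
|\eta|_L(z_i)=|c_i|\cdot|\eta_0|_L(g_iz_i)\leq C|c_i|\to0,
$$
a contradiction.
\end{proof}

\begin{say}[Proof of Theorem \ref{fibr.thm}]\label{pf.fibr}
If $k=0$, take $\tilde Y=\tilde X$. So assume that $k>0$.

By \cite{Cam, Kol93} there are a Zariski dense open set $X^0\subset X$ and a
smooth proper morphism $X^0\to Y^0$ with connected fibers that has the
following two properties. The fundamental group of a fiber has finite image
in $\Gamma$. Every subvariety through a very general point, whose
normalization has this property, lies in a fiber. By (\ref{compact.lem}) the
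fibers have dimension $k$. The connected components of their preimages are
the fibers of a proper submersion $\tilde X^0\to\tilde Y^0$ of connected
manifolds. We need to extend it to all of $\tilde X$.

We use the space of compact $k$-cycles of $\tilde X$; see \cite{BM} for its
properties. A cycle near a fiber lies over a Stein open subset of
$\tilde Y^0$ and has the same volume as a fiber, so it is a fiber. Thus the
fibers form an open subset of an irreducible component ${\mathcal C}$ of the
cycle space. This subset is also closed in the connected, Zariski open set
of those cycles of ${\mathcal C}$ that are contained in $\tilde X^0$. Hence
it is dense in ${\mathcal C}$. It follows that all the cycles in
${\mathcal C}$ have connected support and the same volume, and that those
meeting $\tilde X^0$ are fibers.

By Lelong's inequality, a $k$-cycle has volume $\geq c$ in every unit ball
centered on its support. So the cycles in ${\mathcal C}$ have uniformly
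bounded diameter. By Bishop's compactness theorem, those that meet a given
compact set form a compact subset of ${\mathcal C}$.

Let $\tilde Y$ be the normalization of ${\mathcal C}$ and
${\mathcal U}\subset\tilde Y\times\tilde X$ the support of the universal
cycle. It is the closure of the graph of $\tilde X^0\to\tilde Y^0$. By the
above, the projection $u:{\mathcal U}\to\tilde X$ is proper and
bimeromorphic.

\medskip
{\it Claim \ref{pf.fibr}.1.} The map $u$ is an isomorphism.
\medskip

Proof. For $x\in\tilde X$ the fiber $u^{-1}(x)$ is a compact analytic
subset of $\tilde Y$. The union of the corresponding cycles is a compact
analytic subset of $\tilde X$. It has dimension $\leq k$ by
(\ref{compact.lem}), so it supports only finitely many $k$-cycles of a given
volume. Thus $u$ is finite. Since $\tilde X$ is normal, $u$ is an
isomorphism.
\medskip

We obtain a proper, equivariant surjection $\tilde g:\tilde X\to\tilde Y$
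whose fibers are the supports of our cycles. Since $\tilde g$ is proper,
$\Gamma$ acts properly discontinuously on $\tilde Y$, so $Y:=\tilde Y/\Gamma$
is a normal compact space. Pushing cycles forward to $X$ defines a
holomorphic map from $Y$ to a component of the Chow variety of $X$. A cycle
on $X$ is the push-forward of only countably many cycles on $\tilde X$, so
this map is finite. Hence $Y$ is projective. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{main.thm}]
If $\Gamma$ is finite then $k=n$ and we take $\tilde Y$ to be a point. So
assume that $\Gamma$ is infinite.

By Atiyah's index theorem \cite{Ati}, $\chi(X,\OO_X)$ is the alternating sum
of the von Neumann dimensions of the spaces of $L^2$ harmonic $(0,q)$-forms
on $\tilde X$. Their conjugates are holomorphic, so (\ref{main.thm}.2) gives
a nonzero $L^2$ holomorphic form. By (\ref{top.prop}) and (\ref{fibr.thm}) the
top degree is $2k$ and we get $\tilde g:\tilde X\to\tilde Y$ satisfying
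(\ref{main.thm}.3) and the first part of (\ref{main.thm}.4).

By (\ref{LH.lem}) with $M=\C\Gamma$ we have
$H^*_c(\tilde X,\C)\cong H^*(\Gamma,\C\Gamma)\otimes H^*(\tilde X,\C)$.
Poincar\'e duality shows that $H^*_c(\tilde X,\C)$ and $H^*(\tilde X,\C)$
have the same dimension. Therefore $H^*_c(\tilde X,\C)$ is a free
$H^*(\tilde X,\C)$-module on one generator $\tau$. Again by duality, $\tau$
has degree $2n-2k$ and $H^{2k}(\tilde X,\C)$ is 1-dimensional. The latter is
spanned by $\omega^k$, which is nonzero on every fiber of $\tilde g$. If
$0\neq x\in H^q(\tilde X,\C)$ then $\tau x\neq0$, so $\int\tau xx'\neq0$ for
some $x'\in H^{2k-q}(\tilde X,\C)$. Thus $xx'$ is a nonzero multiple of
$\omega^k$, and $x$ is nonzero on every fiber. This completes
(\ref{main.thm}.4).

Since the fibers have dimension $k$, $R^j\tilde g_*\C=0$ for $j>2k$. The
integral of a closed $2k$-form over a continuous family of compact cycles is
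locally constant, so integration over the cycles of (\ref{pf.fibr}) is a map
of sheaves $R^{2k}\tilde g_*\C\to\C_{\tilde Y}$. The composite
$$
\C_{\tilde Y}\to R\tilde g_*\C
\stackrel{\omega^k}{\longrightarrow}R\tilde g_*\C[2k]
\to R^{2k}\tilde g_*\C\to\C_{\tilde Y}
$$
is multiplication by the volume of these cycles. Hence $H^i(\tilde Y,\C)$
injects into $H^{i+2k}(\tilde X,\C)$, which is zero for $i>0$. This is
(\ref{main.thm}.5). \qed
\end{say}

\begin{say}[Proof of Corollary \ref{npc.cor}]
The group $\Gamma:=\pi_1(X)=\pi_1(B)$ is combable and torsion free. The
universal cover $\tilde X$ is homotopy equivalent to $F$ and its cohomology
comes from $X$. So Theorem \ref{main.thm} applies, and $\Gamma$ acts freely
on $\tilde Y$. Since $\tilde g$ is proper with connected fibers, $\tilde Y$
is simply connected. As it is $\Q$-acyclic, $\pi_i(Y)\otimes\Q=0$ for
$i\geq2$. Take $h:Y\to B$ to be a classifying map of $\tilde Y\to Y$. Then
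$h\circ g$ and the projection $X\to B$ agree on $\pi_1$, so they are
homotopic. \qed
\end{say}

\begin{exmp}\label{exmps}
(1) Let $X=\C^2/\Z^4$ be a simple Abelian surface and $\Z^4\to\Gamma=\Z^2$ a
quotient. Then $\Gamma$ is combable, $\tilde X$ is homotopy equivalent to a
real 2-torus and $H^*(X,\C)\to H^*(\tilde X,\C)$ is onto. However,
$\tilde X$ contains no compact curves. So Theorem \ref{main.thm} is false
without (\ref{main.thm}.2).

(2) By \cite[Thm.1 and Rem.2]{CKSW} there is a smooth projective 5--fold
over $\PP^1$, birational to $\PP^4\times\PP^1\to\PP^1$, that is a homotopy
fiber bundle with simply connected fibers but has singular fibers. Let $X$ be
its pull-back to a curve $D$ of genus $\geq2$, by a map that is unramified
over the critical values. Then $\chi(X,\OO_X)=\chi(D,\OO_D)\neq0$ and the
universal cover satisfies (\ref{hyp.rem}.1). Theorem \ref{main.thm} recovers
$X\to D$, which is not smooth.
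\end{exmp}

\section{Open problems}

We list what separates Theorem \ref{main.thm} from a topological counterpart
of Theorem \ref{semialg.thm}.

Apart from the property $FP_\infty$, combability was used only to get
(\ref{cutoff.lem}.1). For an arbitrary group $\omega^{k+1}$ is still exact on
$\tilde X$, so it vanishes on closed currents with compact support. The
current constructed in (\ref{rank.prop}) has finite mass, but we have no
control on its support.

The cover in (\ref{exmps}.1) is not simply connected. We know of no
counterexample among universal covers, and the factor $\C^r$ in Theorem
\ref{semialg.thm} shows that the case $\chi(X,\OO_X)=0$ should be part of the
picture.

\begin{ques}
Let $\tilde X$ be the universal cover of a smooth projective variety. Do the
conclusions of Theorem \ref{main.thm} hold as soon as $H^*(\tilde X,\Q)$ is
finite dimensional?
\end{ques}

Our proof also leaves open how close $X\to Y$ is to a fiber bundle. By
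(\ref{exmps}.2) one can only expect a homological statement. Results of this
kind over Abelian varieties and ball quotients are in \cite{LMW}.

\begin{ques}
In Theorem \ref{main.thm}, is $H^*(\tilde X,\Q)\to H^*(\tilde X_y,\Q)$ an
isomorphism for every $y$? If $\tilde X$ is simply connected and homotopy
equivalent to a finite CW complex, is $\tilde Y$ contractible?
\end{ques}

\end{document}
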